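\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breaklinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{Rem}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{Thm}[defn]{Theorem}
\newtheorem{Prop}[defn]{Proposition}
\newtheorem{Lem}[defn]{Lemma}
\newtheorem{Cor}[defn]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Fill}{\mathcal{L}}
\newcommand{\dbar}{\overline{\partial}}

\begin{document}
\title{Essential spheres of Lagrangian fillings in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53D12; Secondary 53D40, 57K33}
\keywords{Lagrangian filling, Lagrangian concordance, Legendrian torus knot, framed bordism}

\begin{abstract}
By a theorem of Eliashberg and Polterovich, the Lagrangian discs filling the standard Legendrian unknot in the three-sphere form a contractible space. We show that, for other Legendrian knots, a single component of the space of fillings can have non-trivial homotopy in any prescribed degree. A Legendrian $(2,-m)$ torus link bounds an $(m-2)$-sphere of Lagrangian annuli or M\"obius bands which is contractible as a family of smooth surfaces, but has infinite order as a family of Lagrangians. For the left-handed trefoil this sphere is the orbit of a circle of unitary rotations. The spheres remain essential after concatenation with any Lagrangian concordance, and so do all stably non-trivial homotopy classes that they carry. As an application, every finitely generated abelian group embeds in a homotopy group of the space of exact Lagrangian fillings of some Legendrian knot.
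\end{abstract}

\maketitle

\section{Introduction}

This paper is about the topology of the space of exact Lagrangian fillings of a Legendrian link in the standard contact three-sphere. Let $(z,w)$ be coordinates on $\C^2$, let $\omega$ be the standard symplectic form, and let
\[\lambda=\tfrac12|z|^2\,d\arg z+\tfrac12|w|^2\,d\arg w\]
be its radial primitive. A link $\Lambda\subset S^3$ is Legendrian if $\lambda$ vanishes on it. An \emph{exact Lagrangian filling} of $\Lambda$ is a properly embedded surface $L\subset\C^2$ on which $\lambda$ is exact and which agrees with the cone over $\Lambda$ outside a compact set. We write $\Fill(\Lambda)$ for the space of these fillings.

The basic result on this space is due to Eliashberg and Polterovich \cite{EP}: the disc fillings of the standard unknot form a contractible space. Chantraine, Dimitroglou Rizell, Ghiggini and Golovko \cite{CDGG} used its connectedness to classify the Lagrangian concordances from the unknot to itself. Their argument starts by viewing a concordance as a surface in $\C^2\setminus\{0\}$ and adding the origin. When the negative end is not the standard unknot, the origin becomes a conical singular point. We study the ways of smoothing such a point.

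For other links, a great deal is known about the set $\pi_0\Fill(\Lambda)$. Ekholm, Honda and K\'alm\'an \cite{EHK} distinguished many fillings of positive $(2,n)$ torus links, Casals and Gao \cite{CG} found links with infinitely many fillings, and Thomson \cite{Th} showed that the Hopf link has exactly two. Non-trivial families are known in several neighbouring settings: for Legendrian submanifolds \cite{Ka,SS,OP}, for closed Lagrangians (see \cite{AS,BCL}), and in cotangent bundles of high dimension \cite{DRE}. In very high dimensions even the nearby Lagrangian conjecture fails, according to a recent preprint \cite{OAI}. However, we know of no earlier example of a Legendrian link in $S^3$ for which a component of $\Fill(\Lambda)$ was shown to be non-contractible. In view of the Eliashberg--Polterovich theorem, and of Gromov's theorem that the compactly supported symplectomorphisms of $\C^2$ form a contractible group \cite{Gr}, one could hope that there is none.

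We show that the left-handed trefoil is already such an example, and that there are examples in every degree. For an integer $m\ge3$ consider the Lagrangian cone
\[C_m=\{(z,w)\in\C^2;\ |z|^2=\tfrac m2|w|^2,\ z^mw^2\in\R_{\ge0}\}.\]
Cones of this kind were studied by Schoen and Wolfson \cite{SW}. The link $\Lambda_m=C_m\cap S^3$ is a Legendrian $(2,-m)$ torus link. In the following statement, which is our main result, $\pi^s_d$ denotes the $d$-th stable homotopy group of spheres.

\begin{Thm}\label{thm:main}
For each $m\ge3$ there is a smooth family
\[\Sigma_m\colon S^{m-2}\to\Fill(\Lambda_m),\]
consisting of annuli if $m$ is even and of M\"obius bands if $m$ is odd, with the following properties.
\begin{enumerate}
\item It extends over the $(m-1)$-ball as a family of smoothly embedded surfaces which agree with $C_m$ outside a compact set.
\item If $j\ge1$ and $f\in\pi_j(S^{m-2})$ is mapped to the trivial element of $\pi_j\Fill(\Lambda_m)$, then the image of $f$ in $\pi^s_{j-m+2}$ vanishes.
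\end{enumerate}
In particular, $\Sigma_m$ has infinite order in $\pi_{m-2}\Fill(\Lambda_m)$.
\end{Thm}

\begin{Rem}
\begin{enumerate}
\item The real first homology of an annulus or a M\"obius band is generated by its ends, so every Lagrangian deformation of these fillings which fixes the ends is exact. The conclusion therefore holds in the space of all Lagrangian fillings, exact or not.
\item For the left-handed trefoil $\Lambda_3$, the loop $\Sigma_3$ is the orbit of one M\"obius band under the rotations $(z,w)\mapsto(e^{2i\varphi}z,e^{-3i\varphi}w)$; see Remark \ref{rem:orbit}. That negative two-strand torus knots have non-orientable fillings was already known \cite{CCRSY}.
\item We expect $\Sigma_m$ to be a weak homotopy equivalence, but we do not prove this. Moreover, the core circle of our fillings has Maslov index $2-m$. Whether the components of $\Fill(\Lambda)$ with vanishing Maslov class are contractible is left open.
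\end{enumerate}
\end{Rem}

The fillings in Theorem \ref{thm:main} can be made to agree with $C_m$ outside an arbitrarily small ball. They can thus be used to smooth any singular point modelled on $C_m$. Definition \ref{def:conical} describes the fillings with conical points that we allow. The next result says that the resulting spheres stay essential and are independent of each other.

\begin{Thm}\label{thm:local}
Suppose that $\Lambda$ has a filling with conical points of types $m_1,\dots,m_n$, and let
\[\Sigma\colon S^{m_1-2}\times\dots\times S^{m_n-2}\to\Fill(\Lambda)\]
be the family obtained by smoothing these points. If $j\ge1$ and
\[(f_1,\dots,f_n)\in\pi_j(S^{m_1-2})\times\dots\times\pi_j(S^{m_n-2})\]
lies in the kernel of $\Sigma_*$, then every $f_i$ is stably trivial.
\end{Thm}

An exact Lagrangian cobordism with negative end $\Lambda_m$, in the sense of \cite[Definition 2.1]{CDGG}, acquires a conical point of type $m$ when the origin is added. This gives the following rigidity statement.

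\begin{Cor}\label{cor:conc}
Let $C$ be a Lagrangian concordance from $\Lambda_m$ to $\Lambda$ or, more generally, an exact Lagrangian cobordism each of whose components has a positive end. Then part (2) of Theorem \ref{thm:main} holds for the family in $\Fill(\Lambda)$ obtained by concatenating $\Sigma_m$ with $C$.
\end{Cor}

Using several conical points at once we obtain knots whose spaces of fillings have large homotopy groups.

\begin{Cor}\label{cor:knots}
\begin{enumerate}
\item For every $N$ there are a Legendrian knot $\Lambda\subset S^3$ and a filling $L$ such that $\pi_k(\Fill(\Lambda),L)$ contains $\Z^N$ for all $1\le k\le N$.
\item Let $A$ be a finitely generated abelian group. For every sufficiently large $j$ there are a Legendrian knot $\Lambda\subset S^3$ and a filling $L$ such that $A$ embeds in $\pi_j(\Fill(\Lambda),L)$.
\end{enumerate}
\end{Cor}

Finally, Gromov's contractibility theorem has no analogue relative to a general filling.

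\begin{Cor}\label{cor:symp}
Let $L$ be one of the fillings in Theorem \ref{thm:main}, and let $G$ be the group of compactly supported symplectomorphisms of $\C^2$ which preserve $L$. Then $\pi_{m-3}(G)$ has an element of infinite order.
\end{Cor}

The construction and its detection both come from one linear Riemann--Hilbert problem on the disc, whose cokernel $V$ has dimension $m-1$. A unit vector of $V$ gives an inhomogeneous Cauchy--Riemann equation with no solution, and we turn this equation into an exact filling. The fillings in the family thus surround a holomorphic disc of negative index which none of them can bound. This is detected by discs with moving boundary conditions, whose moduli space turns out to be the zero set of an explicit map to $V$.

Several of these ideas have precedents. Kronheimer \cite{Kr} and Abreu--McDuff \cite{AM} used closed curves of negative index to detect families of symplectic forms, and the spheres above are Lagrangian counterparts of their families. The relation between the absence of holomorphic curves and the existence of symplectic forms making a totally real surface Lagrangian goes back to Duval and Sibony \cite{DS}. Counting discs with moving boundary conditions is the Lagrangian version of Seidel's construction \cite{AS,HLL}, and Savelyev \cite{Sa} developed parametrised versions of the latter. Framed bordism and generalised homology refinements of moduli spaces of discs appear in \cite{Ab,Po}.

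The paper is organised as follows. In Section \ref{sec:background} we fix our conventions and associate a framed bordism class to a family of loops of fillings. In Section \ref{sec:model} we construct the family $\Sigma_m$. Theorems \ref{thm:main} and \ref{thm:local} are proved in Section \ref{sec:proof} by computing the framed bordism class. The corollaries are deduced in Section \ref{sec:applications}.

\section{Background}\label{sec:background}

\subsection{Geometric set-up}
We give $\Fill(\Lambda)$ the direct limit of the $C^\infty$-topologies on the spaces of fillings which are conical outside a given ball. Its homotopy groups can be computed using smooth families that are constant outside a compact subset of $\C^2$, and all families below are of this kind. We write $D_r\subset\C$ for the closed disc of radius $r$, and $D=D_1$.

\begin{defn}\label{def:conical}
A \emph{filling of $\Lambda$ with conical points of types $m_1,\dots,m_n$}, where $m_i\ge3$, is a closed subset $L^\circ\subset\C^2$ with distinct points $q_1,\dots,q_n\in L^\circ$ such that:
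\begin{itemize}
\item $L^\circ\setminus\{q_1,\dots,q_n\}$ is an embedded Lagrangian surface which agrees with the cone over $\Lambda$ outside a compact set, and all its components are unbounded;
\item in some Darboux chart centred at $q_i$ the set $L^\circ$ coincides with $C_{m_i}$; and
\item there is a continuous function on $L^\circ$ which is a primitive of $\lambda$ away from the points $q_i$.
\end{itemize}
\end{defn}

The cone $C_m$ itself is a filling of $\Lambda_m$ with one conical point of type $m$.

\subsection{Pseudo-holomorphic discs with boundary on a loop of fillings}
Fix a filling $L_*\in\Fill(\Lambda)$ and a properly embedded line $\alpha\subset L_*$. Since $\alpha$ is contractible, it can serve as a base point. Fix a non-trivial element $\beta\in\pi_1(L_*,\alpha)$. Let $B$ be either $\R^{j-1}$ or $\R^{j-1}\times[0,1]$, where $j\ge1$.

\begin{defn}\label{def:datum}
A \emph{Floer datum} over $B$ consists of smooth families of
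\begin{itemize}
\item fillings $L_{b,\tau}\in\Fill(\Lambda)$, for $(b,\tau)\in B\times\partial D$;
\item $\omega$-compatible almost complex structures $J_{b,\tau}$ on $\C^2$, for $(b,\tau)\in B\times D$; and
\item complex anti-linear maps $\nu_{b,\tau}(q)\colon T_\tau D\to(T_q\C^2,J_{b,\tau})$, for $(b,\tau,q)\in B\times D\times\C^2$.
\end{itemize}
The datum is \emph{trivial at $b$} if $L_{b,\tau}=L_*$ and $\nu_{b,\tau}=0$ for all $\tau$. We require that:
\begin{enumerate}
\item $L_{b,\tau}=\phi_{b,\tau}(L_*)$ for some smooth family of embeddings $\phi_{b,\tau}$ such that $\phi_{b,1}$ is the inclusion;
\item outside some closed ball $K\subset\C^2$ the map $\phi_{b,\tau}$ is the inclusion, $J_{b,\tau}=i$, and $\nu_{b,\tau}=0$; and
\item the datum is trivial outside a compact subset of $B$.
\end{enumerate}
\end{defn}

Let $\mathcal B$ be the Banach manifold of pairs $(b,u)\in B\times W^{1,4}(D,\C^2)$ such that $u(\tau)\in L_{b,\tau}$ for $\tau\in\partial D$, the point $u(1)$ lies on $\alpha$, and the loop
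\[\gamma(\tau)=\phi_{b,\tau}^{-1}(u(\tau))\]
represents $\beta$. We study the space $\mathcal M\subset\mathcal B$ of solutions to
\begin{equation}\label{eq:floer}
\tfrac12\bigl(du+J_{b,\tau}(u)\circ du\circ i\bigr)=\nu_{b,\tau}(u).
\end{equation}

\begin{Lem}\label{lem:contractible}
The space $\mathcal B$ does not depend on the choice of the embeddings $\phi_{b,\tau}$, and it is weakly contractible.
\end{Lem}

\begin{proof}
For fixed $b$, two choices differ by a loop of compactly supported diffeomorphisms of $L_*$ based at the identity. This changes $[\gamma]$ by the class of the trajectory of a point of $\alpha$. That class is trivial, since $\alpha$ contains points outside the support.

Because $\C^2$ is convex, $(b,u)\mapsto\gamma$ is a weak equivalence from $\mathcal B$ to one component of the space of loops in $L_*$ that start on $\alpha$. This component is equivalent to a component of the based loop space of an open surface, and is therefore weakly contractible.
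\end{proof}

\subsection{Compactness}
Choose a smooth family of functions $h_{b,\tau}$ on $L_*$ with $dh_{b,\tau}=\phi_{b,\tau}^*\lambda$. Write $\tau=e^{i\vartheta}$ on $\partial D$ and put
\[\kappa_{b,\tau}=\lambda(\partial_\vartheta\phi_{b,\tau})-\partial_\vartheta h_{b,\tau}\colon L_*\to\R.\]
This function is locally constant outside $K$, hence bounded. By Stokes' theorem, a smooth element of $\mathcal B$ satisfies
\begin{equation}\label{eq:area}
\int_Du^*\omega=\int_0^{2\pi}\kappa_{b,\tau}(\gamma(\tau))\,d\vartheta\le2\pi\sup|\kappa|.
\end{equation}
For a solution to \eqref{eq:floer} we also have the pointwise estimate
\begin{equation}\label{eq:pointwise}
u^*\omega\ge\bigl(c|du|^2-C|\nu|^2\bigr)\,d\mathrm{vol}_D,
\end{equation}
where $c,C>0$ depend only on bounds for $J$.

\begin{Lem}\label{lem:compact}
The space $\mathcal M$ is compact, and it has no points over those $b$ at which the datum is trivial.
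\end{Lem}

\begin{proof}
If the datum is trivial at $b$, or if $u$ avoids $K$, then $u$ solves an unperturbed Cauchy--Riemann equation with boundary on the exact Lagrangian $L_*$. It is then constant, which is impossible because $\beta$ is non-trivial. Thus $b$ lies in a compact set and $u$ meets $K$.

By \eqref{eq:area} and \eqref{eq:pointwise} the energy of $u$ is uniformly bounded. Outside $K$ the map $u$ is holomorphic with boundary on $L_*$, which has bounded geometry. By the monotonicity lemma \cite{Si}, a disc which meets $K$ and reaches a large distance $R$ from it has area outside $K$ bounded below by a positive multiple of $R$. Hence all solutions lie in a fixed compact set. If their derivatives were unbounded, rescaling would give a non-constant $J_{b,\tau}$-holomorphic sphere, or disc with boundary on $L_{b,\tau}$; see \cite[Chapter 4]{MS}. Exactness excludes both, and compactness follows from elliptic regularity.
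\end{proof}

\subsection{The framed bordism class}\label{sec:framed}
Equation \eqref{eq:floer} defines a Fredholm section $\mathcal F$ of a Banach bundle over $\mathcal B$ whose fibres consist of $(0,1)$-forms of class $L^4$. Let $d$ be its index. We use the standard framed bordism degree of a Fredholm section with compact zero set \cite{ET}, whose definition we recall.

A \emph{reduction} of $\mathcal F$ consists of an open neighbourhood $\mathcal U$ of $\mathcal M$ and a trivialised subbundle $\mathcal U\times W$ of finite rank to which $\mathcal F$ is transverse. If $\mathcal B$ has boundary, transversality is also required along the boundary. Reductions exist since $\mathcal M$ is compact. The preimage $N$ of the subbundle is a finite-dimensional manifold, and $\mathcal F$ restricts to a map $N\to W$ with zero set $\mathcal M$. The virtual bundle $TN-W$ is the index bundle of the linearised Cauchy--Riemann operators. These operators are defined over all of $\mathcal B$. By Lemma \ref{lem:contractible}, $TN-W$ therefore has a preferred stable trivialisation, unique up to homotopy and an overall sign. The preimage of a small regular value, taken in a relatively compact neighbourhood of $\mathcal M$ in $N$, is then a compact stably framed manifold.

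For $B=\R^{j-1}$ this manifold is closed. Its bordism class does not depend on the reduction, and we denote it by
\[\deg\mathcal F\in\Omega^{\mathrm{fr}}_d\cong\pi^s_d.\]
It is defined up to sign. For $d=0$ it is the usual signed count of solutions.

An element of $\pi_j(\Fill(\Lambda),L_*)$ is represented by a family $L_{x,\tau}$, with $(x,\tau)\in\R^{j-1}\times\partial D$, which equals $L_*$ when $|x|\ge1$ or $\tau$ is close to $1$.

\begin{Prop}\label{prop:vanish}
Suppose that such a family is part of a Floer datum over $\R^{j-1}$. If it represents the trivial element of $\pi_j(\Fill(\Lambda),L_*)$, then $\deg\mathcal F=0$.
\end{Prop}

\begin{proof}
A based null-homotopy extends the family of fillings from $\R^{j-1}\times\{0\}$ to $\R^{j-1}\times[0,1]$, in such a way that it is constant over $\R^{j-1}\times\{1\}$. Embeddings $\phi_{b,\tau}$ are obtained by isotopy extension in the last variable, starting from the constant end. By Lemma \ref{lem:contractible} it does not matter that they may differ from the original ones over $\R^{j-1}\times\{0\}$. Extend $J$ independently of the last variable, and extend $\nu$ using a cut-off function which vanishes near $1$. After enlarging $K$ we have a Floer datum that is trivial over $\R^{j-1}\times\{1\}$. By Lemma \ref{lem:compact}, a reduction of the corresponding section gives a framed null-bordism of a representative of $\deg\mathcal F$.
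\end{proof}

\section{Smoothings of the cones}\label{sec:model}

Fix $m\ge3$. We first keep a surface fixed and vary the symplectic form on a fibration over a disc. We then identify the result with a part of the standard $\C^2$.

The base coordinate is $\zeta=s+it=re^{i\theta}$ and the fibre coordinate is $w$. On the fibre we use $\lambda_0=\frac12|w|^2d\arg w$, the area form $\omega_0(a,b)=\operatorname{Im}(\bar ab)$, and the inner product $\langle a,b\rangle=\operatorname{Re}(\bar ab)$. On the base we put $\eta=r^2d\theta$, so that $d\eta=2\,ds\wedge dt$.

\subsection{A linear boundary value problem}
Consider the unitary connection
\[\nabla=d+\tfrac{im}{2}\eta=d+\tfrac m4(\bar\zeta\,d\zeta-\zeta\,d\bar\zeta)\]
on the trivial line bundle over the $\zeta$-plane. Over the unit circle, the real lines $\ell_\zeta=e^{-im\theta/2}\R$ are parallel for $\nabla$.

Let $V$ be the real vector space of polynomials
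\[p(\zeta)=\sum_{l=0}^{m-2}p_l\zeta^l,\qquad p_l=-\overline{p_{m-2-l}}.\]
It has dimension $m-1$. The condition on the coefficients says that $i\zeta p(\zeta)\in e^{im\theta/2}\R$ when $|\zeta|=1$. For $p\in V$ we set
\[g_p=e^{-mr^2/4}\,\overline{p(\zeta)},\qquad\xi_p=g_p\,d\bar\zeta,\qquad\|p\|^2=\frac1\pi\int_D|g_p|^2\,ds\,dt.\]
Given a $(0,1)$-form $\mu$ on $D$, define $\Pi\mu\in V$ by requiring $\xi_{\Pi\mu}$ to be the real $L^2$-orthogonal projection of $\mu$ to $\{\xi_p;\ p\in V\}$.

\begin{Lem}\label{lem:linear}
\begin{enumerate}
\item We have $d_\nabla\xi_p=0$, and $\xi_p(\partial_\theta)\in\ell_\zeta$ for $|\zeta|=1$.
\item For a $(0,1)$-form $\mu$ of class $L^4$ on $D$, the problem
\[\nabla^{0,1}w=\mu,\qquad w(\zeta)\in\ell_\zeta\ \text{ for }|\zeta|=1,\]
has a solution $w\in W^{1,4}$ if and only if $\Pi\mu=0$. The solution is unique and satisfies $\sup|w|\le c_m\|\mu\|_{L^4}$, where $c_m$ depends only on $m$.
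\end{enumerate}
\end{Lem}

\begin{proof}
We have $d_\nabla\xi_p=(\partial_\zeta g_p+\frac m4\bar\zeta g_p)\,d\zeta\wedge d\bar\zeta=0$. On the unit circle, $\xi_p(\partial_\theta)=e^{-m/4}\,\overline{i\zeta p(\zeta)}$, which lies in $\ell_\zeta$. This proves (1).

The loop $\ell_\zeta$ has Maslov index $-m<0$. Hence $\nabla^{0,1}$, with this boundary condition, is an injective Fredholm operator whose cokernel has dimension $m-1$ \cite[Theorem C.1.10]{MS}. This gives uniqueness and, by the Sobolev embedding, the estimate. If $\nabla^{0,1}w=a\,d\bar\zeta$, then (1) implies
\[d\bigl(\omega_0(w,\xi_p)\bigr)=-2\langle a,g_p\rangle\,ds\wedge dt.\]
The one-form $\omega_0(w,\xi_p)$ vanishes on $\partial D$, because $w$ and $\xi_p(\partial_\theta)$ both lie in $\ell_\zeta$. By Stokes' theorem the image of $\nabla^{0,1}$ is contained in $\ker\Pi$. Both spaces have codimension $m-1$, so they coincide.
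\end{proof}

\subsection{A ball of symplectic forms}
Let $\BB\subset V$ be the closed unit ball. For $p\in\BB$ we need a real one-form $a_p$ on the $\zeta$-plane such that
\begin{equation}\label{eq:ap}
da_p=(1-|g_p|^2)\,ds\wedge dt,\qquad a_p|_{T\partial D}=\tfrac12(1-\|p\|^2)\,d\theta.
\end{equation}
To construct it, take the primitive given by radial integration. By Stokes' theorem its restriction to $\partial D$ differs from the required one by $dk_p$, for a unique function $k_p(\theta)$ of mean zero. Subtract $d(\sigma(r)k_p(\theta))$, where $\sigma$ vanishes near $0$ and equals one near $1$. The result depends smoothly on $p$.

Let $\chi(w)$ be a radial cut-off function which equals one for $|w|\le1$ and vanishes near $\{|w|\ge2\}$. Let $0<\epsilon\le1$. We will require $\epsilon$ to be small, \emph{in a way that depends only on $m$ and on the cut-off functions just chosen}. On $E=D_3\times\C$ define
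\[A_p=\tfrac m4|w|^2\eta+\chi(w)\bigl(\epsilon\,\omega_0(\xi_p,w)+\epsilon^2a_p\bigr),\qquad\Theta_p=\lambda_0+A_p,\qquad\Omega_p=d\Theta_p.\]
The form $\Omega_p$ restricts to $\omega_0$ on the fibres, so the $\Omega_p$-orthogonal complement of the fibres is a connection. The horizontal lift of a vector $v$ is $v+X_p(v)$, where
\[\omega_0(X_p(v),\cdot)=d_w\bigl(A_p(v)\bigr).\]
Consequently
\begin{equation}\label{eq:X}
X_p=-\tfrac{im}2\eta\,w+\epsilon Y_p,
\end{equation}
where $Y_p=\xi_p$ for $|w|\le1$ and $Y_p=0$ for $|w|\ge2$. Moreover $Y_p$ is bounded independently of $p\in\BB$ and of $\epsilon$.

Let $F_p$ be the value of $\Omega_p$ on the horizontal lifts of $\partial_s$ and $\partial_t$.

\begin{Lem}\label{lem:curvature}
If $\epsilon$ is small then $F_p>0$ on $E$ for all $p\in\BB$. In particular $\Omega_p$ is symplectic.
\end{Lem}

\begin{proof}
The definition of $X_p$ gives
\[F_p=(d_\zeta A_p)(\partial_s,\partial_t)-\omega_0\bigl(X_p(\partial_s),X_p(\partial_t)\bigr).\]
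For $|w|\le1$ this is a polynomial of degree two in $w$. Its quadratic part is $\frac m2|w|^2$. Its linear part is $\epsilon\,\omega_0\bigl(d_\nabla\xi_p(\partial_s,\partial_t),w\bigr)$, which vanishes by Lemma \ref{lem:linear}. Since $\xi_p(\partial_s)=g_p$ and $\xi_p(\partial_t)=-ig_p$, its constant part is
\[\epsilon^2(1-|g_p|^2)-\epsilon^2\omega_0(g_p,-ig_p)=\epsilon^2.\]
Thus $F_p=\frac m2|w|^2+\epsilon^2$ for $|w|\le1$. For $1\le|w|\le2$ we have $F_p=\frac m2|w|^2+O(\epsilon)$ uniformly in $p$, and for $|w|\ge2$ we have $F_p=\frac m2|w|^2$.
\end{proof}

\subsection{The fillings}

\begin{Prop}\label{prop:embed}
There is a smooth family of proper embeddings $\Phi_p\colon E\to\C^2$, $p\in\BB$, such that:
\begin{enumerate}
\item $\Phi_p^*\lambda=\Theta_p+dS_p$ for a smooth family of functions $S_p$ which vanish for $|w|\ge2$;
\item $\Phi_p(\zeta,w)=(\sqrt{m/2}\,|w|\,\zeta,\,w)$ for $|w|\ge2$; and
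\item the function $\zeta\circ\Phi_p^{-1}$ on $\Phi_p(D_2\times\C)$ extends to a continuous map $\pi_p\colon\C^2\to D_2$, depending continuously on $p$, which sends the complement of $\Phi_p(D_2\times\C)$ to $\partial D_2$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\psi_\zeta\colon\C\to\C$ be the parallel transport along the segment from $0$ to $\zeta$, and put $\Psi(\zeta,w)=(\zeta,\psi_\zeta(w))$. Since $\eta$ vanishes on radial vectors, $\Psi$ is a diffeomorphism of $E$ which is the identity for $|w|\ge2$ and for $\zeta=0$. It takes $r\partial_r$ to its horizontal lift, and therefore
\[\iota_{r\partial_r}\Psi^*\Omega_p=(F_p\circ\Psi)\,\eta.\]
The homotopy formula for the contraction $(\zeta,w)\mapsto(c\zeta,w)$, $c\in[0,1]$, now gives
\[\Psi^*\Theta_p=\lambda_0+H\eta+dS,\qquad H(\zeta,w)=\int_0^1c\,(F_p\circ\Psi)(c\zeta,w)\,dc>0.\]
Here $S$ is obtained by integrating $\iota_{r\partial_r}\Psi^*\Theta_p$ along the contraction, so it vanishes for $|w|\ge2$. In the same region $H=\frac m4|w|^2$.

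Since $\partial_r(r^2H)=r\,F_p\circ\Psi>0$ for $r>0$, the map
\[T(\zeta,w)=\bigl(\sqrt{2H(\zeta,w)}\,\zeta,\,w\bigr)\]
is a proper embedding. It satisfies $T^*\lambda=\lambda_0+H\eta$. Hence $\Phi_p=T\circ\Psi^{-1}$ and $S_p=-S\circ\Psi^{-1}$ have properties (1) and (2). Finally, $\arg z=\arg\zeta$ on the image, and $\Phi_p(D_2\times\C)$ meets each line $\{w=\mathrm{const}\}$ in a star-shaped neighbourhood of $z=0$. We may therefore set $\pi_p=2z/|z|$ on its complement.
\end{proof}

Consider the surface
\[M=\{(\zeta,w)\in E;\ |\zeta|=1,\ w\in\ell_\zeta\}.\]
It is an annulus if $m$ is even and a M\"obius band if $m$ is odd. On $M$ we have $\lambda_0=-\frac m4|w|^2d\theta$, and $\omega_0(\xi_p,w)=0$ by Lemma \ref{lem:linear}. Together with \eqref{eq:ap} this yields
\[\Theta_p|_{TM}=\tfrac12\epsilon^2\chi(w)\,(1-\|p\|^2)\,d\theta.\]
Define
\[L_p=\Phi_p(M),\qquad p\in\BB.\]
By Proposition \ref{prop:embed}, these are embedded surfaces which agree with $C_m$ outside a fixed compact set. When $\|p\|=1$ the surface $L_p$ is an exact Lagrangian filling of $\Lambda_m$, and $\lambda$ has the compactly supported primitive $S_p\circ\Phi_p^{-1}$ on it. We set
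\[\Sigma_m\colon\partial\BB=S^{m-2}\to\Fill(\Lambda_m),\qquad p\mapsto L_p.\]
Part (1) of Theorem \ref{thm:main} holds by construction.

\begin{Rem}\label{rem:orbit}
The construction is equivariant for the circle action given by $(\zeta,w)\mapsto(e^{2i\varphi}\zeta,e^{-im\varphi}w)$ on $E$, by the same formula on $\C^2$, and by $p_l\mapsto e^{i(m-2-2l)\varphi}p_l$ on $V$. For $m=3$ the action on $\partial\BB$ is free and transitive, so $\Sigma_3$ is a single orbit.
\end{Rem}

\subsection{Almost complex structures}
Let $I_p$ be the almost complex structure on $E$ which is multiplication by $i$ on the fibres and the lift of $i$ on the horizontal distribution. By Lemma \ref{lem:curvature} it is compatible with $\Omega_p$. For a map $v=(\zeta,w)$ from a Riemann surface to $E$, the horizontal and vertical components of $\dbar_{I_p}v$ are
\begin{equation}\label{eq:split}
\dbar\zeta\qquad\text{and}\qquad\bigl(dw-X_p(\zeta,w)\circ d\zeta\bigr)^{0,1}.
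\end{equation}

\begin{Lem}\label{lem:J}
There are a smooth family $J_p$, $p\in\BB$, of compatible almost complex structures on $\C^2$, and a closed ball $K_m$ centred at $0$ containing all the sets $\Phi_p(D_3\times D_2)$, such that:
\begin{itemize}
\item $J_p=(\Phi_p)_*I_p$ on $\Phi_p(D_2\times\C)$; and
\item outside $K_m$, all the $J_p$ agree with one dilation-invariant structure $J_\infty$ on $\C^2\setminus\{0\}$.
\end{itemize}
\end{Lem}

\begin{proof}
For $|w|\ge2$ the connection \eqref{eq:X} is linear in $w$, the map $\Phi_p$ is homogeneous in $w$, and neither depends on $p$. So in this region $(\Phi_p)_*I_p$ is the restriction of a dilation-invariant structure on $\{|z|\le3\sqrt{m/2}\,|w|\}\setminus\{0\}$. The space of compatible complex structures on a symplectic vector space is contractible. We can therefore extend this structure to a dilation-invariant $J_\infty$ on $\C^2\setminus\{0\}$, modify it in the unit ball so that it extends over $0$, and interpolate between the result and $(\Phi_p)_*I_p$ over $2\le|\zeta|\le3$.
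\end{proof}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:local}}\label{sec:proof}

Part (2) of Theorem \ref{thm:main} is the case $L^\circ=C_m$ of Theorem \ref{thm:local}, so it remains to prove the latter.

Let $L^\circ$ be a filling of $\Lambda$ with conical points of types $m_1,\dots,m_n$. Dilating $L^\circ$ does not change $\Lambda$. We may thus assume that the conical points are the centres of disjoint closed Darboux balls $U_1,\dots,U_n$ of any large radius $R$, in which $L^\circ$ is given by the cones $C_{m_i}$. Regard $K_{m_i}$ as a subset of $U_i$. The family $\Sigma$ is obtained by replacing $C_{m_i}$ in $U_i$ with the fillings $L_{p}$ of Section \ref{sec:model} for $m=m_i$. Its free homotopy class does not depend on the dilation.

The resulting surfaces are exact. Indeed, on $U_i$ the form $\lambda$ differs from the radial primitive of the chart by the differential of a function $k_i$. By continuity at the vertex, we can choose $k_i$ to agree on $C_{m_i}$ with the primitive given in Definition \ref{def:conical}. This primitive then extends over $L_p$ as $k_i+S_p\circ\Phi_p^{-1}$.

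\subsection{The Floer datum}
Let $\BB_i$ be the ball $\BB$ for $m=m_i$, with a base point $p_i^*\in\partial\BB_i$. Represent $f_i$ by a smooth map
\[f_i\colon\R^{j-1}\times\partial D\to\partial\BB_i\]
which equals $p_i^*$ when $|x|\ge1$ or $\tau$ is close to $1$. By convexity it extends to a smooth map
\[P_i\colon\R^{j-1}\times D\to\BB_i\]
which equals $p_i^*$ for $|x|\ge1$. Put $L_*=\Sigma(p_1^*,\dots,p_n^*)$ and
\[L_{x,\tau}=\Sigma\bigl(f_1(x,\tau),\dots,f_n(x,\tau)\bigr).\]
We take $\phi_{x,\tau}$ to be $\Phi_{f_i(x,\tau)}\circ\Phi_{p_i^*}^{-1}$ in $U_i$ and the inclusion elsewhere.

In $U_i$ we set $J_{x,\tau}=J_{P_i(x,\tau)}$. Outside these balls we use a fixed compatible extension which is standard at infinity. For $v\in T_\tau D$, the derivative of $\tau\mapsto\Phi_{P_i(x,\tau)}$ in the direction $v$ is a vector field $Z(v)$ on $\Phi_{P_i(x,\tau)}(E)$ which vanishes for $|w|\ge2$. Let $\rho(\zeta)$ equal one on $D_2$ and vanish near $\partial D_3$. In $U_i$ we set
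\[\nu_{x,\tau}=(\rho Z)^{0,1},\]
which is supported in $K_{m_i}$, and we extend $\nu$ by zero. This defines a Floer datum over $\R^{j-1}$. The term $\nu$ is chosen so that, for maps of the form
\begin{equation}\label{eq:uv}
u(\tau)=\Phi_{P_i(x,\tau)}(v(\tau)),\qquad v(\tau)\in D_2\times\C,
\end{equation}
the section $\mathcal F$ is identified with $v\mapsto\dbar_{I_{P_i(x,\tau)}}v$.

Now fix an index $i$. We abbreviate $m=m_i$, $f=f_i$, $P=P_i$ and $p^*=p_i^*$. The arc $\Phi_{p^*}(\{1\}\times\ell_1)\cap U_i$ has its two endpoints on $\partial U_i$. Every component of the smooth part of $L^\circ$ is unbounded. We can therefore extend this arc, by two disjoint rays outside the balls $U_1,\dots,U_n$, to a properly embedded line $\alpha\subset L_*$. Let $\beta$ be the class of the core circle $\theta\mapsto\Phi_{p^*}(e^{i\theta},0)$. This circle crosses $\alpha$ transversely in one point, so $\beta$ has infinite order.

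Theorem \ref{thm:local} follows from Proposition \ref{prop:vanish} together with the next statement, applied to each $i$.

\begin{Prop}\label{prop:compute}
If $R$ is sufficiently large, then $\mathcal F$ has index $j-m+2$ and $\deg\mathcal F$ is, up to sign, the stable class of $f$.
\end{Prop}

\subsection{Locating the solutions}
Let $\mathcal G$ be the group of holomorphic automorphisms of $D$ that fix $1$. The map $h\mapsto h(0)$ identifies $\mathcal G$ with the open unit disc.

\begin{Lem}\label{lem:locate}
If $R$ is sufficiently large, then every solution $(x,u)\in\mathcal M$ lies in $U_i$ and has the form \eqref{eq:uv}, where $v=(\zeta,w)$ with $\zeta\in\mathcal G$ and $|w|<1$.
\end{Lem}

\begin{proof}
\emph{Step 1: $u$ lies in $U_i$.} Use the primitives described at the beginning of this section in the definition of $\kappa$. Then $\kappa$ is supported in the union of the sets $K_{m_l}\subset U_l$. The functions $k_l$ cancel in the formula for $\kappa$, so its supremum is independent of $R$. The term $\nu$ is supported in the same sets, where $J$ and $\nu$ are also independent of $R$. By \eqref{eq:area} and \eqref{eq:pointwise}, the area of the part of $u$ outside these sets is bounded independently of $R$.

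As in Lemma \ref{lem:compact}, the disc $u$ meets some $K_{m_l}$, since otherwise it would be constant. In $U_l\setminus K_{m_l}$ it is $J_\infty$-holomorphic with boundary on $C_{m_l}$. Both $J_\infty$ and the cone are dilation-invariant, so the monotonicity lemma holds there with constants independent of $R$. For large $R$, the area bound prevents $u$ from reaching $\partial U_l$. Since $u(1)\in\alpha$, we must have $l=i$. From now on we regard $u$ as a map to the model $\C^2$.

\emph{Step 2: the base component.} Consider the continuous map
\[\zeta\colon D\to D_2,\qquad\zeta(\tau)=\pi_{P(x,\tau)}(u(\tau)).\]
It sends $\partial D$ to the unit circle, so it has degree zero over each point $c$ with $1<|c|<2$. By \eqref{eq:split} it is holomorphic on the open set where $|\zeta|<2$. It cannot equal $c$ on a whole component of this set, because that component would be open and closed in $D$. The compact set $\zeta^{-1}(c)$ is therefore finite, and each of its points contributes positively to the degree. Hence it is empty. Since $D$ is connected, $|\zeta|\le1$ everywhere, and $u$ has the form \eqref{eq:uv}.

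If $\zeta|_{\partial D}$ has degree $e$, then the boundary of $u$ represents $\beta^e$. As $\beta$ has infinite order, $e=1$, and so $\zeta$ is an automorphism of $D$. The condition $u(1)\in\alpha$ says that $\zeta(1)=1$.

\emph{Step 3: the fibre component.} Let $h\in\mathcal G$ be the inverse of this automorphism, and use $\zeta$ as the coordinate on the domain. By \eqref{eq:X} and \eqref{eq:split}, the function $\widetilde w=w\circ h$ takes its boundary values in $\ell_\zeta$ and satisfies
\[\nabla^{0,1}\widetilde w=\epsilon\,Y_{P(x,h(\zeta))}(\zeta,\widetilde w)^{0,1}.\]
The forms $Y_p$ are uniformly bounded. Lemma \ref{lem:linear} thus gives $\sup|\widetilde w|\le C\epsilon$, where $C$ does not depend on $P$, $x$, $h$ or $\epsilon$. For small $\epsilon$ we conclude that $|w|<1$.
\end{proof}

\subsection{The finite-dimensional reduction}

\begin{proof}[Proof of Proposition \ref{prop:compute}]
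For $(x,h)\in\R^{j-1}\times\mathcal G$ define a $(0,1)$-form on $D$ and a vector in $V$ by
\[\mu_{x,h}(\zeta)=\xi_{P(x,h(\zeta))}(\zeta),\qquad O(x,h)=\Pi\mu_{x,h}.\]
Since $P$ takes values in $\BB$, both are bounded by constants depending only on $m$.

Let $\mathcal U\subset\mathcal B$ be the open set of pairs $(x,u)$ of the form \eqref{eq:uv} with $|\zeta|<2$ and $|w|<1$. By Lemma \ref{lem:locate} it contains $\mathcal M$. In this region $Y_p=\xi_p$, so by \eqref{eq:split} the section $\mathcal F$ becomes
\[(x,\zeta,w)\longmapsto\Bigl(\dbar\zeta,\ \bigl((\zeta^*\nabla)w-\epsilon\,\xi_{P(x,\tau)}(\zeta)\circ d\zeta\bigr)^{0,1}\Bigr).\]
Embed the trivial bundle $\mathcal U\times V$ in the target bundle by $q\mapsto(0,(\zeta^*\xi_q)^{0,1})$. This is injective on each fibre, because a map $\zeta$ of boundary degree one cannot be anti-holomorphic and $\xi_q$ has finitely many zeros for $q\ne0$.

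We determine the preimage $N$ of this subbundle. The first component of $\mathcal F$ vanishes exactly when $\zeta=h^{-1}$ for some $h\in\mathcal G$. In terms of $\widetilde w=w\circ h$, the remaining condition is
\[\nabla^{0,1}\widetilde w-\epsilon\mu_{x,h}=\xi_q\qquad\text{for some }q\in V.\]
By Lemma \ref{lem:linear} this forces $q=-\epsilon O(x,h)$, and then $\widetilde w$ exists and is unique. It is bounded by a multiple of $\epsilon$ that depends only on $m$, so $|\widetilde w|<1$ for small $\epsilon$. Thus
\[N\cong\R^{j-1}\times\mathcal G,\qquad\mathcal F|_N=-\epsilon O.\]

The section is transverse to the subbundle. Indeed, the linearisation of $\dbar\zeta$ is a Riemann--Hilbert problem of Maslov index $2$ with one boundary point constraint, and it is surjective. The derivative of the second component with respect to $w$ is surjective modulo $V$ by Lemma \ref{lem:linear}. We have therefore found a reduction in the sense of Section \ref{sec:framed}, and the index is $(j+1)-(m-1)=j-m+2$.

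Since $N$ is contractible, $TN-V$ has only one stable trivialisation up to homotopy and sign. So $\deg\mathcal F$ is, up to sign, the class of the preimage of a small regular value of $O$ with its usual Pontryagin--Thom framing.

It remains to identify this class. Suppose that $x_k\to x$ and that $h_k\in\mathcal G$ satisfies $h_k(0)\to\tau\in\partial D$. Then $h_k$ converges to the constant $\tau$ locally uniformly in the interior of $D$. By dominated convergence,
\[O(x_k,h_k)\longrightarrow\Pi\xi_{P(x,\tau)}=f(x,\tau).\]
Hence, under the identification of $\mathcal G$ with the open disc, $O$ extends to a continuous map
\[\overline O\colon\R^{j-1}\times D\to V.\]
It equals $f$ on $\R^{j-1}\times\partial D$, and it equals $p^*$ for $|x|\ge1$. Its restriction to the boundary of the $(j+1)$-ball $\{|x|\le1\}\times D$ is thus a map to $S^{m-2}$ representing $f$. The framed preimage of a small regular value corresponds, by the Pontryagin--Thom construction, to the suspension of $f$. Its stable class is that of $f$.
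\end{proof}

\section{Knots with large spaces of fillings}\label{sec:applications}

\begin{proof}[Proof of Corollary \ref{cor:conc}]
View $C$ as a surface in $\C^2\setminus\{0\}$. It agrees with $C_m$ near the origin, and by definition $\lambda$ has a primitive on $C$ which is constant on the negative end. Thus $C\cup\{0\}$ is a filling with one conical point of type $m$. Its smoothings are the concatenations of $\Sigma_m$ with $C$, and Theorem \ref{thm:local} applies.
\end{proof}

\begin{Lem}\label{lem:knot}
For any integers $m_1,\dots,m_n\ge3$ there is a Legendrian knot having a filling with conical points of types $m_1,\dots,m_n$.
\end{Lem}

\begin{proof}
Move $C_{m_i}$ off the origin by a small compactly supported Hamiltonian isotopy. The result has a continuous primitive of $\lambda$ that vanishes at infinity. Its radial projection to $S^3$ is compact and has measure zero, so it misses a point. The complement of a point in $S^3$ is contactomorphic to the standard $\R^3$, and any bounded open subset of $\R^3$ admits a contact embedding in any Darboux ball. Contact embeddings lift to embeddings of symplectisations that preserve $\lambda$. We can therefore place the $n$ singular surfaces over disjoint Darboux balls in $S^3$. Their union is a filling, with the required conical points, of a split union of the links $\Lambda_{m_i}$.

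Join the components of this link one at a time by Legendrian ambient surgeries, and concatenate with the corresponding exact Lagrangian one-handle cobordisms \cite{DR,EHK}. Each of these cobordisms is cylindrical outside a neighbourhood of its surgery arc, and has a primitive which vanishes on both ends. The concatenation is therefore exact. Every component of its smooth part is unbounded, and its end is a knot.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:knots}]
For (1), apply Lemma \ref{lem:knot} with $N$ conical points of type $k+2$ for each $k=1,\dots,N$. The $N$ factors $S^k$ generate a subgroup $\Z^N$ of the $k$-th homotopy group of the product of spheres. By Theorem \ref{thm:local}, $\Sigma_*$ is injective on this subgroup.

For (2), write $A=A_1\oplus\dots\oplus A_n$ with each $A_i$ cyclic. Every cyclic group embeds in some $\pi^s_d$. Indeed $\pi_0^s=\Z$, while $\pi^s_{4l-1}$ contains a cyclic group whose order is the denominator of $B_{2l}/4l$, where $B_{2l}$ is the Bernoulli number \cite{Ad}. Any given positive integer divides this denominator for a suitable $l$. Choose $d_i$ with $A_i\subset\pi^s_{d_i}$, let $j\ge2\max_id_i+2$, and put $m_i=j-d_i+2$. By the Freudenthal suspension theorem, $\pi_j(S^{m_i-2})\to\pi^s_{d_i}$ is an isomorphism. For the knot $\Lambda$ given by Lemma \ref{lem:knot}, Theorem \ref{thm:local} then yields an injective homomorphism
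\[A\subset\bigoplus_{i=1}^n\pi_j(S^{m_i-2})\longrightarrow\pi_j(\Fill(\Lambda),L_*).\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:symp}]
The fillings $L_p$ have compactly supported primitives depending smoothly on $p$. Hence $\Sigma_m$ is a smooth family in the orbit $\mathcal O\subset\Fill(\Lambda_m)$ of $L$ under the group of compactly supported symplectomorphisms of $\C^2$. By Hamiltonian isotopy extension this group fibres over $\mathcal O$ with fibre $G$, and by Gromov's theorem \cite{Gr} it is contractible. Therefore $\pi_{m-3}(G)\cong\pi_{m-2}(\mathcal O)$. The class of $\Sigma_m$ has infinite order in the latter group, because it does so in $\pi_{m-2}\Fill(\Lambda_m)$.
\end{proof}

\end{document}
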